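\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\nn}{{\bf n}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\e}{{\text{e}}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eqr}[1]{(\ref{#1})}

\title{Distance between sheets and rigidity of minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the plane and the helicoid are the only complete embedded minimal surfaces in $\RR^3$ with zero flux. Nothing is assumed about the topology, the curvature or the area. Consequently, every other complete embedded minimal surface is determined by its metric, and every intrinsic isometry of a complete embedded minimal surface extends to $\RR^3$. This proves the isometry conjecture of Choi, Meeks and White.

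The proof starts from a differential inequality for the distance between two minimal surfaces, applied here to two sheets of a single surface.
\end{abstract}

\maketitle

\section{Introduction}

Let $X:\Sigma\to\RR^3$ be a connected oriented minimal surface with unit normal $\nn$. The flux of a closed curve $\gamma\subset\Sigma$ is the vector
\begin{align}
	\text{Flux}\,(\gamma)=\int_\gamma \nn\times dX\, .
\end{align}
By minimality, it depends only on the homology class of $\gamma$. We say that $\Sigma$ has {\emph{zero flux}} if it vanishes for every $\gamma$. This means that the conjugate surface $Y:\Sigma\to\RR^3$, given by $dY=\nn\times dX$, is single-valued.

Simply connected surfaces have zero flux. So do many complete immersed surfaces with topology, for instance the Chen--Gackstatter torus. Our main result is that this cannot happen for embedded surfaces:

\begin{Thm}\label{t:main}
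A complete embedded minimal surface in $\RR^3$ with zero flux is a plane or a helicoid.
\end{Thm}

Flux is the obstruction to bending a minimal surface through minimal surfaces. The theorem therefore gives rigidity:

\begin{Cor}\label{c:rigid}
Let $\Sigma\subset\RR^3$ be a complete embedded minimal surface.
\begin{enumerate}
\item Unless $\Sigma$ is a helicoid, every isometric minimal immersion of $\Sigma$ into $\RR^3$ is the restriction of an isometry of $\RR^3$.
\item Every intrinsic isometry of $\Sigma$ extends to an isometry of $\RR^3$.
\end{enumerate}
\end{Cor}

This is the isometry conjecture of Choi, Meeks and White; see \cite{CMW} and the list of conjectures in \cite{MP}. They proved it for properly embedded surfaces with more than one end. It is also known for properly embedded surfaces of finite genus and for various periodic surfaces; see \cite{MP} for references. To our knowledge, it was open for surfaces with one end and infinite genus, even when the curvature is bounded.

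For simply connected surfaces, Theorem \ref{t:main} is the uniqueness of the helicoid, due to Meeks and Rosenberg \cite{MR1} and Colding and Minicozzi \cite{CM2,CM3}. We use that result. What we prove is that zero flux forces simple connectivity.

\vskip1mm
For surfaces of finite total curvature, the standard tool is the deformation of L\'opez and Ros, \cite{LR,PR}. It is defined when the flux is vertical, and it eventually creates self-intersections. The maximum principle forbids a first point of contact, so one gets a contradiction, provided that no contact comes in from infinity. Without a description of the ends, the whole problem is to control the distance between far-away sheets.

Colding and Minicozzi showed in \cite{CM4} that the square root of the distance to a minimal surface is superharmonic on any disjoint minimal surface, and they recovered the half-space theorem of \cite{HM} from this. We use their inequality, and a two-point version of it, in the following three steps. Suppose for the moment that the curvature is bounded.

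First, either $Y$ is Lipschitz for the {\emph{extrinsic}} distance, or there are two sheets whose extrinsic distance is less than a small power of their intrinsic distance (Section \ref{s:dist}). In the first case, small deformations clearly stay embedded.

Second, two such sheets are flat on the scale of their intrinsic distance (Section \ref{s:curv}). For disks this follows from \cite{CM2,CM3}. Here there may be any amount of topology on that scale, and zero flux takes the place of simple connectivity.

Third, the intrinsic distance is bounded below by the difference of the values of $Y$. On two neighboring flat sheets, this difference is small only near one point. The sheets therefore continue around that point and form a spiral staircase (Section \ref{s:spiral}). We bound its pitch at a sequence of heights (Section \ref{s:pitch}), and this is enough to run the deformation.

The curvature bound is removed in Section \ref{s:proof}, using the local picture theorem of Meeks, P\'erez and Ros, \cite{MPR}.

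\section{The distance between two sheets}\label{s:dist}

We will use the following known results. Here $A$ is the second fundamental form, $B_s$ is a ball in $\RR^3$, and $D_s$ is a disk in a plane.

\begin{enumerate}
\item[(F1)] (Proposition $1.1$ in \cite{CM3}.) There is $s_0>0$ so that if a complete embedded minimal surface has injectivity radius at least one and $s\le s_0$, then each component of its intersection with a ball of radius $s$ is a disk, any two points of which have intrinsic distance at most $s/s_0$.
\item[(F2)] (Corollary $0.4$ in \cite{CM2}.) There are $\epsilon_0,C>0$ with the following property. Let $\Sigma_1,\Sigma_2\subset B_s$ be disjoint embedded minimal surfaces with boundaries in $\partial B_s$ that both meet $B_{\epsilon_0 s}$. If $\Sigma_1$ is a disk, then $|A|\le C/s$ on each component of $\Sigma_1\cap B_{s/C}$ that meets $B_{\epsilon_0 s}$.
\item[(F3)] (\cite{MR2,MR3}.) A complete embedded minimal surface with positive injectivity radius is proper. If its curvature is bounded, then it has an embedded tubular neighborhood whose radius depends only on the bound. In particular, it then has uniform local area bounds.
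\item[(F4)] (\cite{CMW}.) A properly embedded minimal surface with more than one end does not have zero flux.
\item[(F5)] (\cite{MR1}.) A properly embedded simply connected minimal surface is a plane or a helicoid.
\end{enumerate}

\vskip1mm
{\emph{Until Section \ref{s:proof}, $\Sigma$ is a non-flat, connected, properly embedded minimal surface with zero flux and injectivity radius at least one.}} For a pair $(p,q)$ of distinct points of $\Sigma$, set
\begin{align}
	d=|p-q|\, ,\qquad \ell=\dist_\Sigma(p,q)\, ,\qquad y=Y(p)-Y(q)\, .
\end{align}
Since $Y$ is an isometric immersion, $|y|\le\ell$. The pair is {\emph{adjacent}} if the open segment from $p$ to $q$ misses $\Sigma$. Since $\Sigma$ separates $\RR^3$, adjacent pairs satisfy
\begin{align}\label{e:opp}
	\langle\nn(p),p-q\rangle\,\langle\nn(q),p-q\rangle\le0\, .
\end{align}

The differential inequalities come from one formula. If $\xi$ is a harmonic map from a planar domain to $\RR^3\setminus\{0\}$ and $\Pi$ is the projection perpendicular to $\xi$, then
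\begin{align}\label{e:basic}
	|\xi|\,\Delta|\xi|=|\Pi\,D\xi|^2=|D\xi|^2-|\nabla|\xi||^2\, .
\end{align}
We apply this to the difference of two conformally parametrized minimal disks; cf.\ the coupling in \cite{N}. For instance, it gives the two-dimensional case of the inequality of \cite{CM4}, in the local form that we need:

\begin{Lem}[\cite{CM4}]\label{l:super}
Let $\Gamma$ be a minimal surface disjoint from a compact minimal surface $\Sigma'$. Then $\dist(\cdot,\Sigma')^{1/2}$ is superharmonic on any open subset of $\Gamma$ where the closest points are interior points of $\Sigma'$.
\end{Lem}

\begin{proof}
Let $q$ be a closest point to $p\in\Gamma$, and let $\alpha\le\pi/2$ be the angle between the two tangent planes. Choose conformal parametrizations $\phi_1$ of $\Gamma$ at $p$ and $\phi_2$ of $\Sigma'$ at $q$ so that, at the origin, $D\phi_1$ is an isometry, $\Pi\,D\phi_1=\text{diag}\,(1,\cos\alpha)$, and $D\phi_2=\frac12(1+\cos\alpha)\,\text{Id}$. For $\xi=\phi_1-\phi_2$, we get at the origin
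\[
	|\xi|\,\Delta|\xi|=\tfrac12\,(1-\cos\alpha)^2\le\tfrac12\,\sin^2\alpha=\tfrac12\,|\nabla|\xi||^2\, .
\]
Thus $\Delta|\xi|^{1/2}\le0$ there. Since $|\xi|$ touches the distance from above, this proves the lemma in the barrier sense, and hence in the usual sense.
\end{proof}

Fix $\delta=\frac1{240}$ and set $\tau(R)=\min\{R,R^\delta\}$.

\begin{Def}
$\Sigma$ is {\emph{thin}} if the infimum of $d/\tau(\ell)$ over adjacent pairs is zero.
\end{Def}

\begin{Pro}\label{p:lip}
If $\Sigma$ has bounded curvature and is not thin, then there is a constant $C$ so that $|y|\le C\,d$ for all pairs.
\end{Pro}

\begin{proof}
Suppose not. Set $\beta=\delta^2/8$ and, for $a>0$, define
\[
	\Psi(R)=R\,(1+a\,R^\beta)^{-(1-\delta/2)/\beta}\, ,\qquad \psi(s)=\log\Psi(\e^s)\, .
\]
Then $\delta/2\le\psi'\le1$ and $(\psi')^2+\psi''\ge\beta$. Let $\kappa$ be the infimum of $d/\Psi(|y|)$ over all pairs with $y\ne0$. By assumption, $\kappa\to0$ as $a\to0$.

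A segment with endpoints in $\Sigma$ either lies in $\Sigma$, in which case $|y|\le d$, or it is divided by $\Sigma$ into finitely many adjacent pairs. Since $\Psi$ is increasing and subadditive, there is a minimizing sequence of adjacent pairs when $\kappa<1$. These satisfy $d\ge c\,\tau(|y|)$ because $\Sigma$ is not thin. Hence, when $\kappa$ is small, $|y|$ and $d$ stay bounded and bounded away from zero along the sequence. Using the curvature bound, translate and pass to a limit of small disks about the two points, together with their conjugates. We get two minimal disks and a pair $(p,q)$ that satisfies \eqr{e:opp}, where $\log d-\psi(\log|y|)$ has a local minimum and $d\le\kappa\,|y|$.

Set $R=|y|$ and $e=(p-q)/d$. The first derivative test shows that both tangent planes make an angle $O(d/R)$ with $e^\perp$. Parametrize the disks conformally by a neighborhood of $0\in e^\perp$, so that the differentials at $0$ are the smallest rotations taking $e^\perp$ to the tangent planes. Then $\xi=p-q$ and $y$ are harmonic maps of this neighborhood. At the origin,
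\[
	|\Pi\,D\xi|\le C\,(d/R)^2\, ,\qquad Dy\,(v)=\pm2\,e\times v+O(\kappa)\,|v|\, ,
\]
where the second equation uses \eqr{e:opp}. Set $s=\log|y|$ and $b=R^2\,|\nabla s|^2$, so that $0\le b\le4+O(\kappa)$. Since $\nabla\log d=\psi'\,\nabla s$, equation \eqr{e:basic} gives
\[
	R^2\,\Delta\log d=-(\psi')^2\,b+O(\kappa^2)\, ,\qquad R^2\,\Delta s=8-2\,b+O(\kappa)\, .
\]
Therefore
\[
	R^2\,\Delta\left(\log d-\psi(s)\right)=-\left((\psi')^2+\psi''\right)b-\psi'\,(8-2\,b)+O(\kappa)\, .
\]
This is negative for small $\kappa$, contradicting the second derivative test.
\end{proof}

\section{A curvature estimate}\label{s:curv}

\begin{Def}
A pair $(p,q)$ is {\emph{flat on scale $L$}} if $d\le L/100$ and $p,q$ lie on disjoint graphs in $\Sigma$, with gradient at most $1/100$, over a disk of radius $L$ centered at the projection of $p$. If the pair is adjacent, we also require that no point of $\Sigma$ lies between the graphs.
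\end{Def}

This section proves the following estimate. All constants in it are universal.

\begin{Thm}\label{t:flat}
There is a constant $C_0$ so that every adjacent pair with $\ell\ge R$ and $d\le C_0^{-2}\,\tau(R)$ is flat on scale $R/C_0$.
\end{Thm}

On small scales, (F1), (F2) and the Harnack inequality give $c_0>0$ so that for $s\le1$
\begin{align}\label{e:small}
	\text{every pair with $\ell\ge s$ and $d\le c_0^2\,s$ is flat on scale $c_0\,s$}\, .
\end{align}
To see the condition for adjacent pairs, note that a point between the graphs would lie on a third graph by (F2), and this graph would cross the segment.

Call a pair {\emph{normal}} if $p-q$ is perpendicular to $T_q\Sigma$. A flat pair becomes normal when $q$ is replaced by the point of its graph closest to $p$. Near a flat normal pair, the normal pairs form a smooth surface parametrized by $p$, and we give this surface the metric $ds^2$ of $\Sigma$ at $p$. Moving in it will be called {\emph{sliding}} the pair. Sliding through flat pairs preserves adjacency, and $q$ moves at most twice as fast as $p$. On this surface, define
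\begin{align}
	\sigma=|A|(p)+|\nabla\log d|\, .
\end{align}
Interior estimates and the Harnack inequality give $\sigma\le C/L$ at a normal pair that is flat on scale $L$. Conversely, if a pair can be slid a distance $L\gg d$ in every direction, through flat pairs with $\sigma\le1/L$, then it is flat on scale $L/C$.

\subsection{Improving the scale}

The next lemma is a variant of an argument in \cite{GL}.

\begin{Lem}\label{l:para}
Let $S$ be a connected immersed minimal surface with a positive solution of $\Delta w+|A|^2\,w=0$. If $\e^{2\varphi}\,ds^2$ is complete for some smooth superharmonic function $\varphi$, then $A=0$ and $w$ is constant.
\end{Lem}

\begin{proof}
Pass to the universal cover. It is stable, so $\int|\nabla\chi|^2+2\,\mathcal K\,\chi^2\ge0$ for compactly supported $\chi$, where $\mathcal K$ is the Gauss curvature. The conformal change preserves the first term and does not decrease the second. By \cite{FS}, no complete conformal metric on the disk satisfies this inequality. Thus the cover is conformally $\CC$, and the positive superharmonic function $w$ is constant.
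\end{proof}

We use this to pass from flatness on one scale to flatness on a much larger scale. The point is that the loss in $d$ is an arbitrarily small power.

\begin{Lem}\label{l:improve}
Given $M\ge1$, there is a constant $C$ with the following property. Suppose that $100\,K\le L\le R$ and that every pair with $\ell\ge R$ and $d\le K$ is flat on scale $L$. Then every pair with
\[
	\ell\ge4\,R\quad\text{and}\quad d\le C^{-2}\,K\,(L/R)^{1/M}
\]
is flat on scale $R/C$. The same holds if both the hypothesis and the conclusion are restricted to adjacent pairs.
\end{Lem}

\begin{proof}
The two versions have the same proof. Set $d_0=K\,(L/R)^{1/M}$. It suffices to show that $\sigma\le C/R$ at normal pairs with $\ell\ge2\,R$ and $d\le d_0$, since this bound also controls $d$ under sliding.

If this fails, there is a sequence of surfaces, constants $K,L,R$, and such pairs $(p_0,q_0)$ with $R\,\sigma\to\infty$. Set $\varrho=R-\dist_\Sigma(p,p_0)-\dist_\Sigma(q,q_0)$. The normal pairs with $\varrho\ge0$ and $d\le K$ are all flat on scale $L$, and they form a compact set. Let $m$ be the maximum of
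\[
	\varrho\,\sigma\,(1+d/d_0)^{-M}
\]
on this set, and let $\varrho_1,\sigma_1,d_1$ be the values at a maximum point. Then $m\to\infty$, so $\varrho_1\,\sigma_1\to\infty$. Since $\varrho\,\sigma\le C\,R/L$, we also have $(d_1/d_0)^M\le C\,R/(L\,m)$. Hence $d_1/K\to0$ and $d_1\,\sigma_1\to0$.

Rescale so that $\sigma_1=1$ and set $w=d/d_1$. Wherever $\varrho\ge\varrho_1/2$, we have $\sigma\le2\,(1+w)^M$. In particular, $\log w$ is $2$-Lipschitz there in the metric $(1+w)^{2M}\,ds^2$. It follows that a ball of any fixed radius in this metric, centered at the maximum point, eventually stays away from $\{\varrho=\varrho_1/2\}$ and $\{d=K\}$, and that $|A|$, $w$ and $1/w$ are uniformly bounded on it. Since $d\to0$, a subsequence converges smoothly to an immersed minimal surface with a positive Jacobi field $w$. In the limit, $(1+w)^{2M}\,ds^2$ is complete and $|A|+|\nabla\log w|=1$ at the base point. This contradicts Lemma \ref{l:para}, because $\log(1+w)$ is superharmonic.
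\end{proof}

\begin{Cor}\label{c:proper}
If $r\ge1$ and $p,q$ lie in the same component of $\Sigma\cap B_r$, then $\ell\le C\,r^7$.
\end{Cor}

\begin{proof}
By \eqr{e:small} and Lemma \ref{l:improve} with $M=1$, there are constants $c,C_1$ so that every pair with $\ell\ge C_1\,r$ and $d\le c/r$ is flat on scale $10\,r$. A path from $p$ to $q$ in $\Sigma\cap B_r$ contains at least $\ell/(C_1\,r)$ points with mutual intrinsic distances at least $C_1\,r$. If there are more than $C\,r^6$ of them, then two are within $c/r$ of each other in $\RR^3$. In that case the whole component lies in a graph with small gradient, and $\ell\le3\,r$.
\end{proof}

\subsection{Surfaces on one side of a graph}

The next lemma is where zero flux enters the estimate. It is false for the catenoid.

\begin{Lem}\label{l:oneside}
There are constants $K_0,C$ with the following property. Let $K\ge K_0$ and $r\ge K^{15}$. Let $\Gamma$ be a minimal graph over $D_r$, through the origin, with gradient at most $1/100$. Suppose that $\Sigma'$ is a union of components of $\Sigma\cap B_r$ that lies above $\Gamma$ and meets $B_K$. Then $\Sigma'$ contains a graph over $D_{r/20}$ that is within $C\,K$ of $\Gamma$ and has no point of $\Sigma'$ below it.
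\end{Lem}

\begin{proof}
Let $\Gamma'=\Gamma-K\,e_3$, and define $\rho$ on $\Gamma'$ to be the minimum of $r/4$ and the distance to $\Sigma'$. Then $\rho\ge K/2$, and $\rho\le2\,K$ at the center. By Lemma \ref{l:super}, $\sqrt\rho$ is superharmonic over $D_{r/2}$. The Caccioppoli and weak Harnack inequalities give
\[
	\int_{D_{r/8}}|\nabla\log\rho|^2\le C\, ,\qquad r^{-2}\int_{D_{r/8}}\sqrt\rho\le C\,\sqrt K\, .
\]
Hence there is a round annulus $\Omega\subset D_{r/10}\setminus D_{r/20}$ of width $K^2$ where $\int_\Omega|\nabla\log\rho|^2\le C\,K^2/r$ and the average of $\sqrt\rho$ is at most $C\,\sqrt K$. On some circle in $\Omega$, the oscillation of $\log\rho$ is then bounded and $\rho\le C\,K$. Since $\rho$ is Lipschitz, $\rho\le C\,K^2$ on $\Omega$, and so
\[
	\int_\Omega|\nabla\rho|^2\le C\,K^6/r\le C\,K^{-9}\, .
\]
A Lipschitz function with oscillation $\omega$ on a unit disk has energy at least $c\,\omega^3$ on the doubled disk. Thus, away from $\partial\Omega$, the oscillation of $\rho$ on unit disks is at most $C\,K^{-3}$. In particular, $\rho\le C\,K$ on $\Omega$.Let $x\in\Gamma'$ lie over the middle half of $\Omega$, let $q$ be a closest point of $\Sigma'$, and let $\alpha$ be the angle between $q-x$ and the upward normal $\nn_{\Gamma'}(x)$. Moving a distance $s\le1$ in $\Gamma'$ toward $q$ decreases $\rho$ by at least $s\sin\alpha-C\,s^2$. Hence $\alpha\le C\,K^{-3/2}$, and
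\[
	|q-x-\rho(x)\,\nn_{\Gamma'}(x)|\le C\,K^{-1/2}\, .
\]
The ball $B_{\rho(x)}(x)$ misses $\Sigma'$. Therefore $\Sigma'\cap B_{s_0}(q)$ lies on one side of a plane that passes within $C/K$ of $q$. By (F1) and (F2), $q$ lies on a graph of definite size with small gradient. Nearby points $x$ give the same graph, since otherwise the lower graph would cross the segment that ends on the upper one. For the same reason, using (F2) again, there is no point of $\Sigma'$ just below these graphs. The rest of the region below them is covered by the balls $B_{\rho(x)}(x)$ or lies below $\Gamma$.

It follows that the lowest part of $\Sigma'$ over a neighborhood of the middle circle $\partial D_s$ of $\Omega$ is the graph of a smooth function $w$. Let $w_0$ solve the minimal surface equation on $D_s$ with $w_0=w$ on $\partial D_s$. By the maximum principle, its graph is within $C\,K$ of $\Gamma$. Sliding this graph up from below shows that no point of $\Sigma'$ lies under it. Thus $\partial_\nu w\le\partial_\nu w_0$ on $\partial D_s$. On the other hand,
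\[
	\int_{\partial D_s}\frac{\partial_\nu w}{\sqrt{1+|Dw|^2}}=0=\int_{\partial D_s}\frac{\partial_\nu w_0}{\sqrt{1+|Dw_0|^2}}\, ,
\]
where the first equality is zero flux and the second is the divergence theorem. The tangential derivatives agree and the integrand is strictly increasing in the normal derivative, so the normal derivatives agree. By the Hopf lemma and unique continuation, the graph of $w_0$ lies in $\Sigma'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:flat}]
By \eqr{e:small}, we may assume that $R$ is large. We claim that for large $K$
\begin{align}\label{e:stage}
	\text{adjacent pairs with $\ell\ge K^{120}$ and $d\le K$ are flat on scale $K^{15}$}\, .
\end{align}
The theorem follows from \eqr{e:stage} with $K^{120}=R/4$ and Lemma \ref{l:improve} with $M=240$.

To prove the claim, set $r=K^{16}$. By Corollary \ref{c:proper}, $p$ and $q$ lie in different components of $\Sigma\cap B_r(p)$. Using these as barriers, \cite{MY} gives a stable minimal surface that has boundary in $\partial B_r(p)$ and separates them (it may contain one of them). This surface meets the segment from $p$ to $q$. By \cite{S}, it contains a graph $\Gamma$ through a point of the segment, with gradient at most $1/1000$, over a disk of radius $c\,r$.

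If $p\notin\Gamma$, apply Lemma \ref{l:oneside} to the component of $\Sigma\cap B_{cr}$ containing $p$. The resulting graph meets the segment between $p$ and $\Gamma$, so it contains $p$ by adjacency. If $p\in\Gamma$, use $\Gamma$ itself. Doing the same for $q$, we get two graphs in $\Sigma$ over a disk of radius $c'\,r$, both within $C\,K$ of $\Gamma$. After decreasing $c'$, their gradients are at most $1/100$.

Suppose that some point of $\Sigma$ lies between them, over the disk of radius $K^{15}$. Apply Lemma \ref{l:oneside} to the part of $\Sigma$ between the graphs, with the lower graph in place of $\Gamma$. This gives a third graph that crosses the segment from $p$ to $q$, which is impossible.
\end{proof}

\section{Spiral staircases}\label{s:spiral}

Since $\ell\ge|y|$, Theorem \ref{t:flat} allows us to slide an adjacent pair for as long as $d$ is small compared with $\tau(|y|)$.

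\begin{Lem}\label{l:blow}
Consider a sequence of adjacent normal pairs with $d/\tau(|y|)\to0$. Then $|y|\,\sigma\to0$. Moreover, rescale so that $|y|=1$ at these pairs. A subsequence of the surfaces obtained by sliding converges to a flat surface on which $dy=2\,\nn\times dX$, and $y$ is a covering map onto $P\setminus\{0\}$ for some affine plane $P$.
\end{Lem}

\begin{proof}
Theorem \ref{t:flat} gives $\sigma\le C/|y|$ wherever $d\le C_0^{-2}\,\tau(|y|)$. Thus $\log d$ and $\log|y|$ are Lipschitz there in the metric $|y|^{-2}\,ds^2$. We get a limit that is complete in this metric and carries a positive Jacobi field, namely the limit of the normalized distances. The two sheets have opposite normals by \eqr{e:opp}, so $dy=2\,\nn\times dX$ in the limit. Hence $y$ is a conformal minimal immersion and $\log|y|$ is subharmonic. Lemma \ref{l:para} gives $\sigma=0$ in the limit, and completeness gives the covering property.
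\end{proof}

Give $\Sigma$ the complex structure for which $Z=X+iY$ is holomorphic, and set
\begin{align}
	H=\tfrac12\,(Z_1+i\,Z_2)\, ,\qquad G=\tfrac12\,(Z_1-i\,Z_2)\, ,\qquad f=Z_3\, .
\end{align}
Then
\begin{align}\label{e:weier}
	x_1+i\,x_2=H+\bar G\, ,\qquad Y_1+i\,Y_2=-i\,(H-\bar G)\, ,\qquad 4\,dG\,dH=-df^2\, .
\end{align}
Horizontal translations of $X$ and $Y$ add arbitrary constants to $G$ and $H$. On a nearly horizontal graph $x_3=u$, one of $|dG|$ and $|dH|$ is $O(|Du|^2)$, according to the orientation.

Write $x_1+i\,x_2=r\,\e^{i\theta}$ and $r=\e^t$. A multi-valued graph is given by a function $u(t,\theta)$, and its {\emph{pitch}} is
\[
	h(t,\theta)=u(t,\theta+2\pi)-u(t,\theta)\, .
\]
From now on, $D$ is the Euclidean gradient and $\nabla$ is the gradient in $(t,\theta)$. The difference of two minimal graphs with bounded gradient satisfies a uniformly elliptic divergence form equation, and this remains true in the conformal coordinates $(t,\theta)$.

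\begin{Pro}\label{p:spiral}
Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $\Sigma$ is thin and has bounded curvature.
\item[(b)] A sequence of translates of $\Sigma$, dilated by factors tending to infinity, converges smoothly with multiplicity one to a helicoid.
\end{enumerate}
Then, after an isometry of $\RR^3$, there are constants $\eta,t_1,C>0$, an integer $j\ge1$, and a $\frac1{500}$-Lipschitz function $t_*(\theta)$ with the following properties.
\begin{enumerate}
\item $\Sigma$ contains a multi-valued graph $u$ over $\cD=\{t\ge t_*(\theta)\}$ with $|Du|\le1$. Its pitch is positive, $|\nabla\log h|\le1$, and $h=\eta\,\tau(r)$ on $\partial\cD$.
\item Over $\cG=\{t\ge\max(t_1,10\,t_*(\theta))\}$, the part of $\Sigma$ with $u\le x_3<u+h$ consists of graphs $u=u_1<\dots<u_{2j}$, and
\[
	|Du_a|\le r^{-0.85}\, ,\qquad |\nabla(u_a-u)|\le h\, ,\qquad h/C\le\partial_\theta u_a\le C\,h\, .
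\]
There are constants $G_a,H_a$ so that, on the graph of $u_a$, we have $G=G_a+O(r^{-0.7})$ when $a$ is odd and $H=H_a+O(r^{-0.7})$ when $a$ is even.
\item For each $z$, these graphs contain all but a bounded part of $\Sigma\cap\{|x_3|\le z\}$.
\end{enumerate}
In case (b), we have $j=1$.
\end{Pro}

Expansions of multi-valued minimal graphs, and the resulting monotonicity in $\theta$, go back to \cite{CM1} and \cite{BB}. We will use the following form of the Cauchy formula. Suppose that $\varphi$ is holomorphic on $[t',t'']\times[\theta-\pi,\theta+\pi]$, and set $\varphi^\#(s)=\varphi(s+i\theta+i\pi)-\varphi(s+i\theta-i\pi)$. If $\zeta=t+i\theta$ and $t'+1\le t\le t''-1$, then
\begin{align}\label{e:cauchy}
	i\,\varphi'(\zeta)=\frac1{2\pi}\int_{t'}^{t''}\frac{\varphi^\#(s)\,ds}{4\cosh^2\frac{s-t}2}+O\left(\omega'\,\e^{t'-t}+\omega''\,\e^{t-t''}\right)\, ,
\end{align}
where $\omega',\omega''$ are the oscillations of $\varphi$ on the two vertical sides. To see this, integrate $\varphi(\xi)/(4\sinh^2\frac{\xi-\zeta}2)$ around the rectangle, and note that the kernel has integral zero on each vertical side.

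\begin{proof}[Proof of Proposition \ref{p:spiral}]
Set $\epsilon=\delta/1000$. We choose $N$ large, then $\epsilon_1$ small, and then $\eta$ small. In this proof, $o(1)$ denotes a quantity that tends to zero with $\eta$.

\vskip1mm
{\emph{Step 1: The first turns.}} In case (a), take adjacent pairs with $d/\tau(\ell)\to0$. For each of them, let $L$ be the supremum of the scales on which it is flat. This is at least $\ell/C_0$, and it is finite by the Bernstein theorem. On the two graphs, $dy$ is close to $2\,\nn\times dX$. Thus we can slide a distance at most $L/4$ to a normal pair with $|y|\ge L/10$, changing $d$ by a bounded factor. Lemma \ref{l:blow} applies to these pairs. The maximality of $L$ implies that $|y|/L$ is bounded and that $0\in P$.

Consequently, after a rigid motion and a translation of $Y$, the surface contains two adjacent multi-valued graphs $u,u'$ over an arbitrarily large ball about some point $(t_0,0)$. We orient $\Sigma$ so that $G$ is nearly constant on the graph of $u$. Call $(t,\theta)$ {\emph{good}} if $u$ and $u'$ are defined and adjacent there and
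\begin{gather}
	|Du|\le\epsilon_1\, ,\qquad |G|\le\epsilon_1\,r\text{ on }u\, ,\qquad |H|\le\epsilon_1\,r\text{ on }u'\, ,\label{e:good1}\\
	|u-u'|\le2\,\eta\,\tau(r)\, ,\qquad |h|\le\eta\,r\, .\label{e:good2}
\end{gather}
We can arrange that $(t_0,0)$ is good, even with $\eta$ in place of $\epsilon_1$. In case (b), we get the same from the two halves of the helicoid, far from its axis.

\vskip1mm
{\emph{Step 2: Estimates along a ray.}} At a good point, \eqr{e:weier} shows that the horizontal part of $y$ is close to $-2\,i\,(x_1+i\,x_2)$. By Theorem \ref{t:flat} and Lemma \ref{l:blow}, both graphs extend over the ball of radius $N$ in the $(t,\theta)$ plane. They remain adjacent and satisfy $r\,|A|=o(1)$ there. Since $\Sigma$ is embedded, either $h\equiv0$ or $h$ has no zeros. For $N$ large, the Harnack inequality gives
\begin{align}\label{e:harn}
	|\nabla(u-u')|\le\epsilon\,|u-u'|\, ,\qquad |\nabla h|\le\epsilon\,|h|
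\end{align}
on the ball of radius $N/2$.

Suppose that $[t',t'']\times\{\theta\}$ is good, and set $r'=\e^{t'}$. On the graph of $u$, the function $\zeta=\log H$ is a conformal coordinate close to $t+i\theta$. The Gauss map $g=df/dH$ is holomorphic, $|g|$ is comparable to $|Du|$, and $dG=-\frac14\,g^2\,dH$. Two points whose $\zeta$ coordinates differ by $2\pi i$ have horizontal distance $|G^\#|$. Thus
\[
	r\,|g^\#|\le C\,|h|+o(1)\,|G^\#|\, ,\qquad |\partial_tG^\#|\le C\,r\,|g^\#|\, .
\]
We have $|G^\#(t')|\le r'$, and $|h|\le\eta\,r'\,\e^{\epsilon(t-t')}$ by \eqr{e:harn}. Gronwall's inequality gives $|G^\#|\le C\,r'\,\e^{\epsilon(t-t')}$, and hence $|g^\#|\le o(1)\,\e^{-(1-\epsilon)(t-t')}$. Applying \eqr{e:cauchy} to $g$ on a slightly longer interval gives
\begin{align}\label{e:gauss}
	|g'(\zeta)|\le o(1)\left(\e^{-(1-2\epsilon)(t-t')}+\e^{t-t''}\right)\, .
\end{align}
In particular, the normal varies by $o(1)$ along the interval, however long it is.

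\vskip1mm
{\emph{Step 3: Extending outward and inward.}} Move outward from $(t_0,0)$. By \eqr{e:gauss}, $|Du|$ stays $o(1)$. Integrating $dG$ and $dH$ then shows that \eqr{e:good1} holds strictly, while \eqr{e:harn} shows that \eqr{e:good2} improves. Thus the whole ray is good, and the normal has a limit along it. Rotate so that this limit is vertical.

If $h\equiv0$, then both graphs close up and $\Sigma$ has at least two ends. This is ruled out by (F4). After a reflection, we may assume that $h>0$. Adjacency and \eqr{e:harn} give $|u-u'|\le2\,h$.

Along the ray, the quantities $|Du|$, $|G|/r$ on $u$, $|H|/r$ on $u'$, and $h/\tau(r)$ all tend to zero. Repeating the extension from Step 2 in the $\theta$ direction, we see that every ray $\{\theta=\text{constant}\}$ is good for large $t$, with $g\to0$. If $[t',\infty)\times\{\theta\}$ is good, then \eqr{e:gauss} gives
\begin{align}\label{e:decay}
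	|g|\le o(1)\,(r'/r)^{1-2\epsilon}\, .
\end{align}
The same bound holds for $|Du'|$ by \eqr{e:harn}. Hence $G$ on $u$ and $H$ on $u'$ have limits as $t\to\infty$, and these do not depend on $\theta$. Translate so that both limits are zero. Then both functions are bounded by
\begin{align}\label{e:decayG}
	o(1)\,r'\,(r'/r)^{1-4\epsilon}\, .
\end{align}
By \eqr{e:decay} and \eqr{e:decayG}, the inequalities \eqr{e:good1} are strict at $t'$. We can therefore move inward along each ray until $h=\eta\,\tau(r)$. Let $t_*(\theta)$ be the value where this happens. The function $\log(h/\tau(r))$ has $t$ derivative at most $-\delta/2$, and its $\theta$ derivative is at most $\epsilon$ in size. Thus $t_*$ is finite and $\frac1{500}$-Lipschitz. This proves (1).

\vskip1mm
{\emph{Step 4: Monotonicity.}} Set $r_*=\e^{t_*}$, and use \eqr{e:decay} and \eqr{e:decayG} with $r'=r_*$. They show that $u(t,\theta)$ and $\re f|_{\zeta=t+i\theta}$ differ in $C^1$ by at most $C\,r_*\,(r_*/r)^{1.8}$. Apply \eqr{e:cauchy} to $f$, let $t''\to\infty$, and take real parts. Since the kernel is positive, \eqr{e:harn} gives
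\begin{align}\label{e:mono}
	\frac h{10}-C\,\frac{r_*^2}r\le\partial_\theta u\le h+C\,\frac{r_*^2}r\, .
\end{align}
On $\cG$, we have $r_*\le r^{1/10}$ and
\begin{align}\label{e:hbounds}
	\eta\,\tau(r_*)\,(r_*/r)^\epsilon\le h\le\eta\,\tau(r_*)\,(r/r_*)^\epsilon\le r^{\delta/5}\, .
\end{align}
Thus, when $t_1$ is large, $C\,r_*^2/r\le h/100$ and $|Du|\le r^{-0.88}$. These bounds, and the bound $h\le r^{\delta/5}$, also hold on the $N$-neighborhood of $\cG$.

\vskip1mm
{\emph{Step 5: The other sheets.}} In case (b), the graph of $u'$ is adjacent to the graph of $u$ on both sides at $(t_0,0)$. By Theorem \ref{t:flat}, this persists along the extension. So exactly one sheet lies between $u$ and $u+h$.

In case (a), work over a Euclidean disk of radius $r/2$ centered at a point of the $N$-neighborhood of $\cG$. Suppose that we have found consecutive graphs $u_1<\dots<u_a<u+h$ over the concentric disk of radius $s\ge r/4$. Take a point of the graph of $u_a$ over the disk of radius $s-\sqrt r$, together with the first point of $\Sigma$ above it. This pair is adjacent, with $d\le2\,r^{\delta/5}$ and $\ell\ge\sqrt r$. By Theorem \ref{t:flat}, it is flat on scale $\sqrt r/C_0$. The resulting pieces of $\Sigma$ are trapped between $u$ and $u+h$, so they are nearly horizontal. They fit together into a graph $u_{a+1}$ over the disk of radius $s-\sqrt r$. By (F3), we reach $u+h$ after at most $C\,r^{\delta/5}$ steps, well before the radius drops to $r/4$.

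The number of sheets is constant, and it is even because the normals alternate. The Harnack inequality gives $|\nabla(u_a-u)|\le\epsilon\,h$. Together with Step 4 and integration of $dG$ and $dH$, this proves (2).

Finally, fix a large $t$. By \eqr{e:decay}, $|u(t,\theta)|\le r^{3\epsilon}$ for $|\theta|\le4\pi$. Move around the circle in either direction. As long as $|u|\le r^{\delta/30}$ on the preceding turn, we have $h\le r^{\delta/20}$, and \eqr{e:hbounds} shows that we stay well inside $\cG$. By properness, $u$ eventually passes $\pm r^{\delta/30}$. Hence every point of $\Sigma$ at radius $r$ with $|x_3|\le r^{\delta/30}$ lies between two consecutive turns. This proves (3).
\end{proof}

The next corollary follows the use of level sets in \cite{MR1}.

\begin{Cor}\label{c:crit}
In the setting of Proposition \ref{p:spiral}, suppose that $\Sigma$ is not simply connected. Then $x_3$ has a critical point on $\Sigma$, and $j\ge2$.
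\end{Cor}

\begin{proof}
Suppose that there is no critical point. By (2) and (3), there is a vector field $W$ on $\Sigma$ with $dx_3(W)=1$ that, in each slab, is tangent to the cylinders $\{r=\text{constant}\}$ outside a compact set. Its flow shows that $\Sigma$ is the product of $\RR$ with a connected level set. The function $Y_3$ is strictly monotone along this level set, so it is not a circle. Thus $\Sigma$ is simply connected, which is a contradiction.

Now take a critical level, intersect it with a large disk, and orient its edges so that $Y_3$ increases. We get a finite directed graph without directed cycles, with $2j$ boundary points. Each interior vertex has equally many incoming and outgoing edges. The graph is therefore a union of $j$ directed paths, none of which visits a vertex twice. A critical point has at least two incoming edges, so $j\ge2$.
\end{proof}

\section{Bounding the pitch}\label{s:pitch}

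In this section, $\Sigma$ is thin and has bounded curvature, and the coordinates are those of Proposition \ref{p:spiral}. The conjugate surface is no longer Lipschitz. We show that its horizontal part is still Lipschitz along enough level sets.

\begin{Pro}\label{p:levels}
There are a constant $C$ and heights $z_k$, with $z_k\to\pm\infty$ as $k\to\pm\infty$, so that
\begin{align}\label{e:levlip}
	|H(p)-H(q)|+|G(p)-G(q)|\le C\,|p-q|
\end{align}
in each of the following two cases:
\begin{enumerate}
\item[(i)] $x_3(p)=x_3(q)=z_k$ for some $k$.
\item[(ii)] $x_3(p)=x_3(q)\in[-z,z]$ and $\max\{r(p),r(q)\}\ge r_z$, where $z$ is arbitrary and $r_z$ depends on $z$.
\end{enumerate}
\end{Pro}

By (F3), consecutive sheets are separated by at least some $c>0$. In particular, $h\ge c$, $t_*$ is bounded below, and $\partial_\theta u_a$ has a positive lower bound on $\cG$. The key is an upper bound for the gradient. It comes from the positivity of the flux through a horizontal disk.

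\begin{Lem}\label{l:sector}
Given $B$ and $\Lambda$, there is $C=C(\Sigma,B,\Lambda)$ so that if $t_*(\theta_0)\le B$, then
\[
	|\nabla u_a|\le C\quad\text{on}\quad\{t\ge C,\ |\theta-\theta_0|\le\Lambda\,t\}\subset\cG\, .
\]
\end{Lem}

\begin{proof}
Shift $\theta$ so that $\theta_0=0$, and set $\zeta=t+i\theta$. A Harnack chain in the Lipschitz domain $\cD$ gives $h\le C\,(2+|\zeta|)^C$. Since $h=\eta\,\tau(r)$ on $\partial\cD$, it follows that $t_*\le C\log(2+|\theta|)$. Hence $\cG$ contains the $10$-neighborhood of
\[
	\cG_b=\{t\ge b\,\log(2+|\theta|)\}
\]
for some $b=b(\Sigma,B)$.

On the graph of $u_a$, use the conformal coordinate $\log(H+\bar G_a)$ when $a$ is odd, and $\log(\bar G+H_a)$ when $a$ is even. This differs from $\zeta$ by $O(r^{-1.7})$. In this coordinate, $x_3$ and $\pm Y_3$ become harmonic functions $U_a$ and $V_a$, where we choose the sign so that
\[
	\partial_tV_a=\partial_\theta U_a\, ,\qquad \partial_\theta V_a=-\partial_tU_a\, .
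\]
Up to $O(r^{-1})$ in $C^1$, they agree with $u_a$ and with the value of $\pm Y_3$ at the point of the graph over $\zeta$. Set $V=\sum_aV_a$. After increasing $b$, Proposition \ref{p:spiral} gives on a neighborhood of $\cG_b$ that
\begin{align}\label{e:Vt}
	\partial_tV\ge h/C\ge c/C\, ,\qquad |\nabla u_a|+|\nabla V_a|\le C\,|\nabla V|\, .
\end{align}
The holomorphic function $\partial_tV-i\,\partial_\theta V$ has positive real part. By the Schwarz--Pick lemma, $|\nabla V|$ is comparable at points a bounded distance apart, and it grows at most polynomially.

Given $(t,\theta)\in\cG_b$, let $E$ be the horizontal disk of radius $\e^t$ at height $u(t,\theta)$. Its boundary meets $\Sigma$ in exactly $2j$ points, one on each $u_a$, at angles $\theta_a\in[\theta-2\pi,\theta]$. At each of them, $V_a$ increases in the outward direction along the level set. Integrating $dY_3$ along $\Sigma\cap E$ gives
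\begin{align}\label{e:flux}
	\sum_aV_a(t,\theta_a)=\int_{\Sigma\cap E}|\nabla_\Sigma\,x_3|+O(r^{-1})\, .
\end{align}
Combining this with \eqr{e:Vt}, we get
\begin{align}\label{e:Vlow}
	V\ge-C\,|\nabla V|\quad\text{on }\cG_b\, .
\end{align}
At a fixed base point, the integral in \eqr{e:flux} is bounded, by the divergence theorem and the local area bounds. Thus $|V|\le C\,(2+|\zeta|)^C$, with constants depending only on $\Sigma$ and $B$.

We claim that $V\ge-1$ on $\cG_{b'}$ when $b'$ is large. If $V<-1$ at a point $\zeta\in\cG_{b'}$, follow the curve of steepest descent for length $t/4$. This curve stays in $\cG_b$. By \eqr{e:Vlow}, $|V|$ is at least $\e^{t/(4C)}$ at its end. For large $b'$, this contradicts the polynomial bound and proves the claim.

The map $\omega=\zeta-2\,b'\log\zeta$ is univalent on $\{t>4\,b'\}$, and it takes a subdomain of $\cG_{b'}$ onto the half-plane $\{\re\omega>4\,b'\}$. Thus $V+2$ is a positive harmonic function on a half-plane, with a bound at one point. The gradient of such a function is bounded on any smaller sector away from its vertex. Since $\omega/\zeta\to1$ and $\omega'\to1$ at infinity, the lemma follows from \eqr{e:Vt}.
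\end{proof}

\begin{proof}[Proof of Proposition \ref{p:levels}]
Lemma \ref{l:sector} with $\theta_0=0$ shows that $h(T,0)$ stays bounded as $T\to\infty$. Suppose that $t_*(\theta)\to\infty$ as $\theta\to+\infty$. Then $h\to\infty$ along that half of $\partial\cD$. Apply the weak Harnack inequality at the boundary (theorem $8.26$ in \cite{GT}) in a ball of radius comparable to $T$ about $(t_*(T),T)$, and follow it with a Harnack chain of bounded length. This gives $h(T,0)\to\infty$, which is a contradiction. The same argument applies as $\theta\to-\infty$.

Hence there are $B$ and angles $\theta_k\to\pm\infty$ with $t_*(\theta_k)\le B$. Fix a large $t_2$ and set $z_k=u(t_2,\theta_k)$. By Lemma \ref{l:sector},
\begin{align}\label{e:zk}
	|u(t,\theta_k)-z_k|\le C\,t\quad\text{for }t\ge t_2\, ,
\end{align}
with $C$ independent of $k$. Likewise, $|u(t,0)|\le C\,t$. Compare these at $t=C\log|\theta_k|$, using the lower bound for $\partial_\theta u$. This gives $z_k\to\pm\infty$.

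By \eqr{e:zk} and the same lower bound, there are $\Lambda$ and $\bar r$, independent of $k$, so that the part of the level set $\{x_3=z_k\}$ with $r\ge\bar r$ lies on the graphs $u_a$ over $\{|\theta-\theta_k|\le\Lambda\,t\}$. After increasing $\bar r$, Lemma \ref{l:sector} gives $|\nabla u_a|\le C$ within distance $10$ of this part in the $(t,\theta)$ plane.

We also have $|H|+|G|\le C\,(1+r)$ on the whole level set. For $r\ge\bar r$, this follows from Proposition \ref{p:spiral}. For $r\le\bar r$, it then follows from Corollary \ref{c:proper}, since the level set has no compact component.

Let $p,q$ lie on this level set, let $r=\max\{r(p),r(q)\}$, and fix a small $c_1>0$. If $|p-q|\ge c_1\,(1+r)$, then \eqr{e:levlip} follows from the last bound. Otherwise, we claim that $\ell\le2\,|p-q|$, which also gives \eqr{e:levlip}. When $r\le2\,\bar r$, the claim follows from (F3). When $r\ge2\,\bar r$, the heights of the sheets change by at most $C\,c_1$ between the projections of $p$ and $q$. Distinct sheets are separated by at least $c$, so $p$ and $q$ lie on the same sheet, and the claim follows. This proves (i).

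The proof of (ii) is the same, using the sector about $\theta_0=0$. Once $r_z$ is large enough, none of the constants depends on $z$.
\end{proof}

\section{Deforming the surface}\label{s:proof}

Suppose that $\Sigma$ has zero flux, and fix a vertical direction. The L\'opez--Ros deformation is the family
\begin{align}
	X_\lambda=\left(\lambda\,H+\lambda^{-1}\,\bar G,\ x_3\right):\Sigma\to\CC\times\RR\, ,\qquad\lambda>0\, .
\end{align}
By \eqr{e:weier}, each $X_\lambda$ is a conformal minimal immersion with zero flux. Its metric is comparable to that of $X_1=X$, and its Gauss map differs from that of $X$ by a M\"obius transformation. Thus completeness and curvature bounds are preserved, locally uniformly in $\lambda$. We will use the following lemma from \cite{LR}; see also \cite{PR}.

\begin{enumerate}
\item[(F6)] If $\Sigma$ is not flat and $x_3$ has a critical point, then some $X_\lambda$ is not injective.
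\end{enumerate}

\begin{Lem}\label{l:open}
Let $\Sigma$ be as in Section \ref{s:dist}, with bounded curvature. If $\Sigma$ is thin, take the vertical direction from Proposition \ref{p:spiral}. Otherwise, take any vertical direction. Then $X_\lambda$ is injective for all $\lambda$ near $1$.
\end{Lem}

\begin{proof}
If $\Sigma$ is not thin, this is immediate from Proposition \ref{p:lip}.

Suppose that $\Sigma$ is thin. A {\emph{collision}} is a pair of distinct points with the same image under $X_\lambda$. Such points have the same height. There is $\kappa>0$ so that, for $|\lambda-1|\le\kappa$, no pair satisfying \eqr{e:levlip} is a collision, and no pair with $\ell\le\kappa$ is a collision. Fix $k$. By Proposition \ref{p:levels}, the collisions with $z_{-k}\le x_3\le z_k$ lie in a compact set of pairs and avoid the two boundary heights. Hence the set of $\lambda\in[1-\kappa,1+\kappa]$ having such a collision is closed.

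This set is also open. At a collision, the two minimal disks cannot coincide, since analytic continuation would then give collisions at height $z_k$. They therefore meet transversally at points arbitrarily close by, and this persists under a small change of $\lambda$. Since the set does not contain $\lambda=1$, it is empty. As $\kappa$ does not depend on $k$, the lemma follows.
\end{proof}

\begin{Pro}\label{p:bounded}
Theorem \ref{t:main} holds when the curvature is bounded.
\end{Pro}

\begin{proof}
Let $\Sigma$ be a counterexample. By (F3) and (F5), it is proper and not simply connected. Every injective $X_\lambda$ is again a counterexample, and it satisfies the assumptions of Section \ref{s:dist} after a dilation. For any vertical direction, the set $I$ of $\lambda$ where $X_\lambda$ is injective is closed in $(0,\infty)$. This is because the tubular neighborhoods in (F3) have locally uniform radius.

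Suppose first that no counterexample is thin. Take the vertical direction to be the normal at some point. By Lemma \ref{l:open}, $I$ is open. Thus $I=(0,\infty)$, contradicting (F6).

We may therefore assume that $\Sigma$ is thin. Take the vertical direction from Proposition \ref{p:spiral}, and let $\lambda\in I$. The surface $X_\lambda(\Sigma)$ contains the image of the graph of $u$, whose blow-downs converge to the horizontal plane. If $X_\lambda(\Sigma)$ is thin, then the direction that Proposition \ref{p:spiral} assigns to it must again be vertical, since otherwise the two multi-valued graphs would cross. Whether or not $X_\lambda(\Sigma)$ is thin, Lemma \ref{l:open} shows that $I$ contains a neighborhood of $\lambda$. Hence $I=(0,\infty)$. By Corollary \ref{c:crit}, $x_3$ has a critical point, and we again contradict (F6).
\end{proof}

To deal with small topology, we use the following consequence of the local picture theorem on the scale of topology. See theorem $1.1$ in \cite{MPR} and the description of its singular cases in section $4$ there.

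\begin{enumerate}
\item[(F7)] If a complete embedded minimal surface in $\RR^3$ has injectivity radius zero, then there are translated and dilated compact pieces $M_i$ of it for which one of the following holds.
\begin{itemize}
\item The $M_i$ converge smoothly, with multiplicity one, to a connected properly embedded minimal surface whose injectivity radius is one.
\item The $M_i$ converge, away from a singular set, to a lamination with a planar leaf. They contain closed curves that converge with multiplicity two to a segment joining two singular points in the closure of such a leaf. The fluxes of these curves converge to a vector whose length is twice that of the segment.
\end{itemize}
\end{enumerate}
The curves in the second case run out along one sheet and back along the next. Both the direction of travel and the normal are reversed, so the two contributions to the flux add.

\begin{proof}[Proof of Theorem \ref{t:main}]
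Suppose first that the injectivity radius is positive, so that $\Sigma$ is proper by (F3). By Proposition \ref{p:bounded}, it suffices to rule out unbounded curvature.

If the curvature is unbounded, dilate about points where it is almost maximal, so that $|A|(0)=1$ and $|A|\le2$ on balls that exhaust $\RR^3$. A subsequence converges to a minimal lamination with bounded curvature. Its leaves are proper by (F3), and the leaf through the origin is not flat. By the strong half-space theorem \cite{HM}, this is the only leaf. The multiplicity is one, since otherwise its universal cover would carry a positive Jacobi field, contradicting Lemma \ref{l:para}. Thus the leaf has zero flux, and it is a helicoid by Proposition \ref{p:bounded}.

We are now in case (b) of Proposition \ref{p:spiral}, so $j=1$. By Corollary \ref{c:crit}, $\Sigma$ is simply connected. By (F5), it is a helicoid, which has bounded curvature. This contradiction proves the theorem when the injectivity radius is positive.

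Suppose finally that the injectivity radius is zero, and apply (F7). The second alternative contradicts zero flux. In the first, the limit has zero flux and injectivity radius one. By what we have just proved, it is a plane or a helicoid. This is impossible, since both have infinite injectivity radius.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:rigid}]
Both claims are clear for the plane. By a classical theorem of Schwarz (see \cite{Ca}), any isometric minimal immersion of $\Sigma$ into $\RR^3$ is given on the universal cover, up to an isometry of $\RR^3$, by $\cos\alpha\,X+\sin\alpha\,Y$ for a constant $\alpha$. If $\Sigma$ is neither a plane nor a helicoid, then $Y$ has a nonzero period by Theorem \ref{t:main}. This forces $\sin\alpha=0$ and proves (1).

Applying (1) to the composition of $X$ with an intrinsic isometry gives (2), except for the helicoid. The helicoid has metric $\cosh^2t\,(dt^2+d\theta^2)$, whose isometries are $(t,\theta)\mapsto(\pm t,\pm\theta+c)$. These are induced by screw motions and by rotations through $\pi$ about lines in the helicoid.
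\end{proof}

\end{document}
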